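\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}[theorem]{Open Problem}
\newcommand{\Crt}{\operatorname{Crt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\sfp}{\mathsf p}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
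\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Quenched and annealed universality of complexity]{Quenched Universality and the Range of Annealed Universality for the Complexity of Spherical $p$-Spin Landscapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge3$. We count the critical points of the pure spherical $p$-spin Hamiltonian, without regularization, for independent couplings with bounded densities. No Gaussian component is required. If all moments are finite, the typical number of critical points in an energy window grows at the Gaussian rate $\theta_p$ wherever that rate is positive. Under a stretched-exponential tail bound, the annealed rate lies between $\theta_p$ and $\max\{\theta_p,0\}$, and is therefore universal up to the ground-state energy $E_0$.

For identically distributed couplings there are three cases. Annealed universality stops exactly at $E_0$ if the law is not sub-Gaussian. It continues beyond $E_0$, but fails at high energy, if the law is sub-Gaussian but not sharp sub-Gaussian. It holds at all energies if the law is sharp sub-Gaussian. The quenched theorem appears to be new even for Gaussian couplings when $3\le p\le31$.
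\end{abstract}

\maketitle

\section{Introduction}

\subsection{The question and the answer}

For $p\ge3$ and independent centered couplings $J_I$ of variance one, set
\[
 H_N(\sqrt N x)=\sqrt N\sum_{i_1,\dots,i_p=1}^N J_{i_1\cdots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\R^N,\quad |x|=1.
\]
Let $\Crt_N(B)$ be the number of critical points of $H_N$ on the sphere at which $H_N/N\in B$. For Gaussian couplings, Auffinger, Ben Arous and \v Cern\'y \cite{ABC} found the exponential rate of $\E\Crt_N(B)$. It equals $\theta_p(B):=\sup_B\theta_p$, for an explicit function $\theta_p$ that is positive exactly on an interval $(-E_0,E_0)$.

Kim \cite{Kim} asked how much of this survives for other couplings. The main theorem there produces a smooth, compactly supported law with $2p$ Gaussian moments and two contrasting properties. A mollified Kac--Rice functional on incoherent frames has Gaussian asymptotics, yet the true annealed count exceeds the Gaussian rate in a window of high energy. The paper does not determine the true rate for any non-Gaussian law. It ends with the problem of finding hypotheses under which the annealed or the quenched count is universal. We answer both questions for laws with a bounded density.

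\begin{theorem}[Informal]
Let the couplings be i.i.d., with a bounded density and stretched-exponential tails. For every interval $B$ that has nonempty interior and meets $(-E_0,E_0)$,
\[
 \frac1N\log\Crt_N(B)\to\theta_p(B)\ \text{ in probability},\qquad
 \frac1N\log\E\Crt_N(B)\to\theta_p(B).
\]
The threshold $E_0$ cannot be improved. The second limit holds for all nondegenerate intervals if and only if $\E e^{tJ_I}\le e^{t^2/2}$ for all $t\in\R$.
\end{theorem}

The precise statements are Theorems~\ref{thm:quenched}--\ref{thm:class}. Two observations drive the proofs.

\begin{enumerate}[label=\textbf{(\Alph*)},leftmargin=2.3em]
\item \emph{Localization cannot create exponentially many critical points.} Split $x=(w,y)$, where $w$ holds $o(N)$ large coordinates, and freeze every coupling with at most one index among the others. The frozen couplings act on $y$ only as an external field. Whatever that field is, the Kac--Rice integral is at most the Gaussian one with the sphere replaced by the ball. The rate of the latter is $\max\{\theta_p,0\}$.

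\item \emph{The determinant can be removed from the second moment.} We weight each critical point by the reciprocal of its Hessian determinant. The first two moments of the weighted count then involve only densities of gradients, which a local limit theorem evaluates up to a factor $1+o(1)$. The determinant is needed only on the exponential scale, and at one point at a time.
\end{enumerate}

The closest earlier results concern Gaussian-divisible couplings $\sqrt{1-t}\,G_I+\sqrt t\,X_I$ with $t<1$ fixed, where Kac--Rice can be applied conditionally on $X$. Chen, Lu and Sen \cite{CLS} prove annealed universality when the $X_I$ are sharp sub-Gaussian. They also suggest that this condition marks a dichotomy. Kivimae and McKenna \cite{KM} prove the annealed lower bound when the $X_I$ are subexponential, for mixed as well as pure models. Theorem~\ref{thm:annealed} contains both results for the pure model. Sawhney and Sellke \cite{SS} prove universality of the free energy and the ground state.

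As far as we know, quenched results were confined to Gaussian couplings. Subag \cite{Subag} proved concentration of the count for $2\sqrt{(p-1)/p}<|u|<E_0$, and Subag and Zeitouni \cite{SZ} reached the remaining energies for $p\ge32$. Their conclusion, that the count divided by its mean tends to one, is finer than ours where it applies. Their restriction on $p$ comes from correlated determinants, which (B) avoids.

Our three-way classification parallels the large deviations of the top eigenvalue of a Wigner matrix \cite{GH,AGH,CDG}. The idea of separating a localized from a delocalized component comes from \cite{AGH,CDG}.

\subsection{Contributions}

\begin{enumerate}[label=\arabic*.,leftmargin=2.3em]
\item \emph{Quenched universality} holds at all energies and for every $p\ge3$ (Theorem~\ref{thm:quenched}).
\item \emph{Annealed universality} holds on $[-E_0,E_0]$ without sub-Gaussianity, Gaussian divisibility, or matching of moments beyond the second (Theorem~\ref{thm:annealed}). In particular, a random tensor has $(p-1)^{N/2+o(N)}$ real unit eigenvectors, both typically and on average.
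\item \emph{The universality class} is exactly the sharp sub-Gaussian laws (Theorem~\ref{thm:class}). The obstruction of \cite{Kim} never occurs below $E_0$, and it can occur at any energy above $E_0$ (Corollary~\ref{cor:sharp}).
\end{enumerate}

\subsection{Inputs and scope}

Besides textbook facts, we use Ball's geometric form of the Brascamp--Lieb inequality \cite{Ball}, Talagrand's convex concentration inequality \cite{Tal}, and Bai's convergence rate in the semicircle law \cite{Bai}. Each is stated where it is used. Corollary~\ref{cor:sharp} also uses a family of laws constructed in \cite{Kim}. We work with the exact count throughout and do not pass through the de-regularization defects of \cite{Kim}.

Two things are not proved. Laws with atoms are covered only after adding noise of size $N^{-1/3}$. For sub-Gaussian laws that are not sharp, we bound the annealed rate at high energy but do not compute it.

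\subsection{Organization}

Section~\ref{sec:model} states the results. Sections~\ref{sec:llt} and~\ref{sec:hess} estimate gradient densities and Hessian spectra. Section~\ref{sec:upper} carries out (A) and Section~\ref{sec:lower} carries out (B). Section~\ref{sec:proofs} treats the localized obstruction and completes the proofs.

\section{Model, assumptions, and main results}\label{sec:model}

\subsection{The two tensor models}

Let $\Sp$ be the unit sphere of $\R^N$, and write $H_N(\sqrt Nx)=\sqrt Nf(x)$ with
\[
 f(x)=\sum_{I\in\cI}J_I\,m_I(x).
\]
In the \emph{ordered model}, $\cI=[N]^p$ and $m_I(x)=x_{i_1}\cdots x_{i_p}$. In the \emph{symmetric model}, $\cI$ consists of the multisets of size $p$, and $m_I(x)=\sqrt{d_I}\,x_{i_1}\cdots x_{i_p}$, where $d_I\le p!$ is the number of orderings of $I$. In both models $\sum_Im_I(x)m_I(x')=\ip x{x'}^p$, and all results below apply to both.

Let $U(r)=\int\log|r-t|\,\rho_{\rm sc}(\mathrm dt)$, where $\rho_{\rm sc}$ is the semicircle law on $[-2,2]$. Then $U(r)\le r^2/4-1/2$, with equality for $|r|\le2$, and
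\begin{equation}\label{eq:U}
 U(a+a^{-1})=\log|a|+\frac1{2a^2},\qquad |a|\ge1.
\end{equation}
The Gaussian complexity is
\begin{equation}\label{eq:theta}
 \theta_p(u)=\frac12+\frac12\log(p-1)-\frac{u^2}2+U(r),\qquad r=u\sqrt{\frac p{p-1}}.
\end{equation}
It is even and strictly decreasing on $[0,\infty)$, and $E_0$ is its positive zero. A \emph{window} is a nonempty finite union of nondegenerate intervals, bounded or not. We write $\underline\Theta(B)$ and $\overline\Theta(B)$ for the lower and upper limits of $N^{-1}\log\E\Crt_N(B)$.

\subsection{Density and tail assumptions}

The $J_I$ are always independent, centered and of variance one. Their laws may depend on $I$ and $N$. We use the following conditions.
\begin{itemize}[leftmargin=4.5em]
\item[(Den)] For large $N$, every $J_I$ has a density bounded by $N^{1/3}$.
\item[(Mom)] $\sup_{N,I}\E|J_I|^j<\infty$ for every $j$.
\item[(Wei)] $\sup_{N,I}\E\exp(c|J_I|^\gamma)<\infty$ for some $c>0$ and $\gamma\in(0,1]$.
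\item[(SG$_\sigma$)] $\E e^{tJ_I}\le e^{\sigma^2t^2/2}$ for all $t,N,I$.
\end{itemize}
Each of the last two implies the one before it. Sharp sub-Gaussianity is (SG$_1$). Condition (Den) holds for any fixed law with a bounded density. It also holds for $\sqrt{1-N^{-2/3}}\,X_I+N^{-1/3}G_I$, with $G_I$ standard Gaussian and independent of an arbitrary $X_I$.

\subsection{Quenched and annealed universality}

\begin{theorem}[Quenched universality]\label{thm:quenched}
Assume {\rm(Den)} and {\rm(Mom)}. For every window $B$,
\[
 \frac1N\log\bigl(1+\Crt_N(B)\bigr)\longrightarrow\max\{\theta_p(B),0\}\quad\text{in probability}.
\]
\end{theorem}

\begin{theorem}[Annealed bounds]\label{thm:annealed}
Assume {\rm(Den)} and {\rm(Mom)}, and let $B$ be a window.
\begin{enumerate}[label=\rm(\roman*),leftmargin=2.3em]
\item $\underline\Theta(B)\ge\theta_p(B)$.
\item Under {\rm(Wei)}, $\overline\Theta(B)\le\max\{\theta_p(B),0\}$.
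\item Under {\rm(SG$_\sigma$)}, there is $c=c(p,\sigma)>0$ such that
\[
 \overline\Theta(B)\le\max\{\theta_p(B),-c\},\qquad
 \overline\Theta(B)\le\sup_{u\in B}\Bigl\{\theta_p(u)+(1-\sigma^{-2})\frac{u^2}2\Bigr\}.
\]
\end{enumerate}
\end{theorem}

\subsection{The range of annealed universality}

Call a window $B$ \emph{universal} if $\underline\Theta(B)=\overline\Theta(B)=\theta_p(B)$. Put $B_u=\{v:|v|\ge u\}$. For a law $\mu$ with logarithmic moment generating function $\Lambda$, let
\[
 \sigma_\mu^2=\sup_{t\ne0}\frac{2\Lambda(t)}{t^2}\in[1,\infty].
\]

\begin{theorem}[Classification]\label{thm:class}
Let the $J_I$ be i.i.d.\ with a fixed law $\mu$ that has a bounded density and satisfies {\rm(Wei)}. Every window meeting $[-E_0,E_0]$ is universal. Moreover:
\begin{enumerate}[label=\rm(\roman*),leftmargin=2.3em]
\item If $\sigma_\mu=1$, every window is universal.
\item If $1<\sigma_\mu<\infty$, there is $E_\mu>E_0$ such that every window meeting $(-E_\mu,E_\mu)$ is universal. As $u\to\infty$, both $\underline\Theta(B_u)$ and $\overline\Theta(B_u)$ equal $-u^2/(2\sigma_\mu^2)+O(\log u)$, so $B_u$ is not universal for large $u$.
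\item If $\sigma_\mu=\infty$, then $\underline\Theta(B_u)=\overline\Theta(B_u)=\max\{\theta_p(u),0\}$ for all $u\ge0$. Thus $B_u$ is not universal for any $u>E_0$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Sharpness for bounded disorder]\label{cor:sharp}
For every $u>E_0$ and every $j$, some symmetric, compactly supported law with a smooth density and $2j$ Gaussian moments satisfies $\underline\Theta(B_u)>\theta_p(u)$.
\end{corollary}

\subsection{Conventions}

Throughout, $N$ is large, the constants $c,C$ do not depend on $N$, and
\[
 \delta=10^{-3},\qquad\tau=N^\delta,\qquad a_N=\sqrt{p(p-1)N}.
\]
A coupling is \emph{truncated} if it is conditioned on $|J_I|\le\tau$. A quantity is \emph{negligible} if it is smaller than every power of $N$. By (Mom), truncation changes each fixed moment negligibly, and $\Pp(\max_I|J_I|>\tau)$ is negligible.

A critical point is a solution $(x,\lambda)\in\Sp\times\R$ of $\nabla f(x)=\lambda x$. By Euler's identity its energy $u$ satisfies $\lambda=p\sqrt Nu$, so that $r=\lambda/a_N$ in \eqref{eq:theta}. Let $A=A(x,\lambda)$ be the compression of $\nabla^2f(x)-\lambda$ to $x^\perp$, and put $D=|\det A|$.

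\section{Kac--Rice slices and a local limit theorem}\label{sec:llt}

\subsection{Slices}

Let $L:\R^\cI\to\R^d$ be linear and onto, with columns $b_I$. Put $\Sigma=LL^{\mathsf T}$ and define the \emph{leverages} $\ell_I=b_I^{\mathsf T}\Sigma^{-1}b_I$, whose sum is $d$. Fix bounded Borel densities $\rho_I$ for the couplings. For Borel $F\ge0$ set
\[
 \E[F;\,LJ=z]=(\det\Sigma)^{-1/2}\int_{\{LJ=z\}}F(J)\prod_I\rho_I(J_I),
\]
where the integral is with respect to Lebesgue measure on the affine subspace. Then $\sfp(z)=\E[1;LJ=z]$ is a density of $LJ$. If $L$ is already onto on a subset of the coordinates, Fubini's theorem lets us compute a slice by conditioning on the other coordinates.

The geometric Brascamp--Lieb inequality \cite{Ball} states that if $u_I$ are unit vectors and $\sum_Ic_Iu_Iu_I^{\mathsf T}=\Id$ with $c_I>0$, then
\begin{equation}\label{eq:BL}
 \int\prod_Ig_I(\ip{u_I}\xi)^{c_I}\dd\xi\le\prod_I\Bigl(\int_\R g_I\Bigr)^{c_I}\qquad(g_I\ge0).
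\end{equation}
Suppose all $\ell_I<1$. Applied on $\ker L$ with $c_I=1-\ell_I$, it shows that $\sfp(z)$ is a bounded multilinear form in translates of the $\rho_I\in L^{1/(1-\ell_I)}$. Translation is continuous in these spaces. Hence $\sfp$ is continuous, and the Fourier estimates below hold at every $z$.

\begin{lemma}[Kac--Rice formula]\label{lem:KR}
Almost surely every critical point has $D>0$, and there are at most $2(p-1)^N$ of them. For Borel $F\ge0$,
\[
 \E\sum_{(x,\lambda)\text{ critical}}F(J,x,\lambda)=\int_\Sp\int_\R\E[FD;\,\nabla f(x)=\lambda x]\dd\lambda\dd x.
\]
The same formula holds for pairs of critical points with $x'\ne\pm x$, with Jacobian $D(x,\lambda)D(x',\lambda')$ and the slice of $(\nabla f(x),\nabla f(x'))$.
\end{lemma}

\begin{proof}
The map $J\mapsto\nabla f(x)$ is onto, since its matrix $\Sigma$ is $p\,\Id+p(p-1)xx^{\mathsf T}$. Hence the triples $(J,x,\lambda)$ with $\nabla f(x)=\lambda x$ form a smooth manifold. The Jacobian of $(x,\lambda)\mapsto\nabla f(x)-\lambda x$ is $D$. Sard's theorem for the projection to $J$ gives nondegeneracy, and B\'ezout's theorem gives the ceiling. The formula is the coarea formula applied to the projections to $J$ and to $(x,\lambda)$; see \cite[Section~13.2]{BCSS}. For pairs, surjectivity is part of Lemma~\ref{lem:two} below.
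\end{proof}

\subsection{A local limit theorem}

Combining Fourier inversion with \eqref{eq:BL} is Ball's method for sections of the cube \cite{Ball}; see also \cite{LPP}. We use it in a regime where it loses nothing.

\begin{lemma}\label{lem:llt}
Let $X_I$ be independent and centered, with variance one, bounded fourth moments, and densities at most $CN^{1/3}$. Suppose $\sum_Ib_Ib_I^{\mathsf T}=\Id_d$ and $\ell:=\max_I|b_I|^2\le N^{-9/10}$. The density $\sfp$ of $\sum_IX_Ib_I$ satisfies
\[
 \sup\sfp\le(2\pi)^{-d/2}e^{Cd\ell}.
\]
If $d\ell\to0$, then $\sfp(z)=(2\pi)^{-d/2}\bigl(e^{-|z|^2/2}+o(1)\bigr)$ uniformly in $z$.
\end{lemma}

\begin{proof}
Let $\phi_I$ be the characteristic function of $X_I$. We need three facts about it.
\begin{itemize}[leftmargin=2em]
\item Symmetrization gives $|\phi_I(t)|^2\le1-t^2+Ct^4$.
\item Plancherel's theorem gives $\int|\phi_I|^2\le CN^{1/3}$.
\item For fixed $t_0>0$ and $|t|\ge t_0$, we have $|\phi_I(t)|\le1-cN^{-2/3}$. Indeed, $1-|\phi_I(t)|=\E[1-\cos(tX_I-\psi)]$ for some $\psi$. Also $\Pp(|X_I|\le2)\ge3/4$, while the part of $[-2,2]$ on which the integrand is below $cN^{-2/3}$ has probability at most $1/4$ for small $c$.
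\end{itemize}
Put $\ell_I=|b_I|^2$, discard the $I$ with $\ell_I=0$, and let $g_I(t)=|\phi_I(\sqrt{\ell_I}\,t)|^{1/\ell_I}$. If $t_0$ is small and $|\sqrt{\ell_I}\,t|\le t_0$, then $g_I(t)\le e^{-t^2/2}+C\ell_It^4e^{-t^2/4}$. Since $N\le\ell_I^{-10/9}$, the remaining $t$ contribute at most
\[
 C(1-cN^{-2/3})^{1/\ell_I-2}\ell_I^{-1/2}N^{1/3}\le C\ell_I
\]
to $\int g_I$. Thus $\int g_I\le\sqrt{2\pi}(1+C\ell_I)$, and \eqref{eq:BL} yields
\begin{equation}\label{eq:L1}
 \int|\widehat\sfp\,|\le(2\pi)^{d/2}e^{Cd\ell}.
\end{equation}
Fourier inversion gives the first claim.

Now let $d\ell\to0$, and let $\xi$ be standard Gaussian in $\R^d$. Then $Q=\sum_I\ip{b_I}\xi^4$ has mean at most $3d\ell$. When $Q$ is small,
\[
 \log\widehat\sfp(\xi)=-\frac{|\xi|^2}2-\frac\ii6\sum_I\E X_I^3\,\ip{b_I}\xi^3+O(Q).
\]
The cubic sum has mean zero. Because $|\sum_Ic_Ib_I|^2\le\sum_Ic_I^2$, the Gaussian Poincar\'e inequality bounds its variance by $C\,\E Q$. So $\widehat\sfp(\xi)e^{|\xi|^2/2}\to1$ in probability. By \eqref{eq:L1} its mean modulus is at most $1+o(1)$, so Scheff\'e's lemma gives convergence in $L^1$. Fourier inversion gives the second claim.
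\end{proof}

\subsection{Exponential tilts}

Write $\sfp^G$ for the density of $\mathcal N(0,\Sigma)$, and put $\kappa_I=\E J_I^3$.

\begin{lemma}\label{lem:tilt}
Let $L$ act on a subset of the couplings, all of them truncated. Suppose $L$ is onto, $d\le2N$, and $\ell:=\max_I\ell_I\le N^{-19/20}$. Let $\xi\in\R^d$ and $\vartheta=L^{\mathsf T}\xi$, with $\norm\vartheta_\infty\le1/\tau$.
\begin{enumerate}[label=\rm(\alph*),leftmargin=2.3em]
\item For every $z$,
\[
 \sfp(z)\le\frac{\exp\{-\ip\xi z+\frac12|\vartheta|^2+C(1+N\ell+(N+|\vartheta|^2)\norm\vartheta_\infty)\}}{(2\pi)^{d/2}(\det\Sigma)^{1/2}}.
\]
\item If $z=\Sigma\xi$, $\ell\le N^{1-p+1/20}$ and $\norm\vartheta_\infty\le N^{(1-p)/2+1/20}$, then
\[
 \sfp(z)=(1+o(1))\,\sfp^G(z)\exp\Bigl\{\sum_I\kappa_I\Bigl(\frac{\vartheta_I^3}6-\frac{\ell_I\vartheta_I}2\Bigr)\Bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_I$ be the logarithmic moment generating function of the truncated $J_I$. For $|t|\le1/\tau$, up to negligible errors,
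\[
 \Lambda_I=\tfrac12t^2+\tfrac16\kappa_It^3+O(t^4),\qquad\Lambda_I'=t+O(t^2),\qquad\Lambda_I''=1+\kappa_It+O(t^2).
\]
Tilt the law of $J_I$ by $e^{\vartheta_IJ_I}$, and let $\sfp^\vartheta$ be the resulting density of $LJ$. Then
\[
 \sfp(z)=\exp\Bigl\{-\ip\xi z+\sum_I\Lambda_I(\vartheta_I)\Bigr\}\sfp^\vartheta(z).
\]
The tilted covariance is $\Sigma^{1/2}(\Id+M)\Sigma^{1/2}$, where $\norm M_{\rm op}\le C\norm\vartheta_\infty$ up to a negligible error. After centering and whitening, the tilted variables satisfy the hypotheses of Lemma~\ref{lem:llt}, with leverages at most $2\ell$. This proves (a).

In (b), the quantities $\sum_I\vartheta_I^4$, $d\norm\vartheta_\infty^2$ and $d\ell$ all tend to zero. Hence
\[
 \sum_I\Lambda_I(\vartheta_I)=\tfrac12|\vartheta|^2+\tfrac16\sum_I\kappa_I\vartheta_I^3+o(1),\qquad
 \log\det(\Id+M)=\sum_I\kappa_I\ell_I\vartheta_I+o(1).
\]
The tilted mean is $L(\vartheta+e)=z+Le$, where $|e|^2\le C\sum_I\vartheta_I^4+o(1)\to0$. Thus $z$ lies within $o(1)$ of the mean in whitened coordinates. Apply the second part of Lemma~\ref{lem:llt}, and use $\ip\xi z=|\vartheta|^2=z^{\mathsf T}\Sigma^{-1}z$.
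\end{proof}

\section{The Hessian spectrum at all points}\label{sec:hess}

Let $\Delta(x)$ be the Kolmogorov distance between $\rho_{\rm sc}$ and the empirical spectral distribution of $M(x)=\nabla^2f(x)/a_N$. The next lemma combines the methods of \cite{Chatterjee,GZ}. Related pointwise estimates appear in \cite{CLS}.

\begin{lemma}\label{lem:esd}
Suppose the couplings are truncated, or are replaced by $J_I\1_{\{|J_I|\le\tau\}}$. With probability at least $1-e^{-N^{1+\delta}}$,
\begin{equation}\label{eq:good}
 \sup_\Sp|f|\le N^{1/2+2\delta},\qquad\sup_{x\in\Sp}\Delta(x)\le CN^{-1/20}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta=N^{-1/10}$ and $\phi_t(s)=\pi^{-1}\arg(s-t+\ii\eta)$, and let $F(x,t)=N^{-1}\Tr\phi_t(M(x))$. Both $f$ and $F$ are $N^C$-Lipschitz in $(x,t)$. So it suffices to control them on a net of $\Sp\times[-3,3]$ with $e^{CN\log N}$ points. Hoeffding's inequality gives $\Pp(|f(x)|>\frac12N^{1/2+2\delta})\le2e^{-cN^{1+2\delta}}$, which handles $f$.

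Let $C_I=\nabla^2m_I(x)/a_N$. Then $\norm{C_I}_{\rm op}\le CN^{-1/2}$ and $\sum_I\norm{C_I}_{\rm HS}^2\le CN$. Differentiating the resolvent gives $|\partial_I^3F|\le CN^{-1}\eta^{-3}\norm{C_I}_{\rm op}\norm{C_I}_{\rm HS}^2$. Replacing the couplings by Gaussians one at a time therefore changes $\E F$ by $O(\eta^{-3}N^{-1/2})$. For Gaussian couplings, the compression of $M(x)$ to $x^\perp$ is a GOE matrix with off-diagonal variance $1/N$. Its expected spectral distribution is within $CN^{-1/4}$ of $\rho_{\rm sc}$ in Kolmogorov distance \cite{Bai}. Thus $\E F=\int\phi_t\dd\rho_{\rm sc}+O(N^{-1/5})$.

The function $\phi_t$ is a difference of two convex $C/\eta$-Lipschitz functions, and $\norm{M(x)}_{\rm HS}\le CN^{-1/2}|J|$. So $F$ is a difference of two convex $C/(N\eta)$-Lipschitz functions of $J$. By \cite{Tal}, a convex $1$-Lipschitz function of independent variables in $[-\tau,\tau]$ deviates from its mean by $h$ with probability at most $Ce^{-ch^2/\tau^2}$. Hence $\Pp(|F-\E F|>N^{-1/20})\le e^{-N^{3/2}}$. A union bound and the inequalities
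\[
 \1_{\{s\le t-\sqrt\eta\}}-\sqrt\eta\le\phi_t(s)\le\1_{\{s\le t+\sqrt\eta\}}+\sqrt\eta
\]
complete the proof.
\end{proof}

\begin{lemma}\label{lem:det}
Suppose that $\Delta(x)\le N^{-c}$, that $\norm{\nabla^2f(x)}_{\rm op}$ and $|\lambda|$ are at most $N^C$, and that $N^{-C}\le\eta\le1$. Then, uniformly,
\[
 |\det(A+\ii\eta)|=a_N^N\exp\{NU(\lambda/a_N)+o(N)\}.
\]
\end{lemma}

\begin{proof}
Compression to $x^\perp$ changes the Kolmogorov distance by $O(1/N)$. Put $r=\lambda/a_N$. The function $s\mapsto\log|s-r+\ii\eta/a_N|$ has total variation $O(\log N)$ on $[-N^C,N^C]$, and its semicircle integral is $U(r)+O(\eta/a_N)$. Integrate by parts.
\end{proof}

\section{Upper bounds}\label{sec:upper}

\subsection{Removing the localized coordinates}

Fix $C_0\ge1$ and $0<\gamma_0\le\delta$. Let $\Omega_N$ be the event on which
\begin{itemize}[leftmargin=2em]
\item $\max_I|J_I|\le N^{C_0}$;
\item at most $N^{1-\gamma_0}$ of the $|J_I|$ exceed $\tau$;
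\item the array $J_I\1_{\{|J_I|\le\tau\}}$ satisfies \eqref{eq:good}.
\end{itemize}
Under (Mom), $\Pp(\Omega_N)\to1$. Under (Wei), take $C_0=2/\gamma$ and $\gamma_0=\gamma\delta/2$. The second condition then fails with probability at most $(CN^pe^{-c\tau^\gamma})^{N^{1-\gamma_0}}$, so $\Pp(\Omega_N^c)\le e^{-N^{1+c}}$. By the ceiling in Lemma~\ref{lem:KR},
\begin{equation}\label{eq:offOmega}
 \frac1N\log\E[\Crt_N(\R)\1_{\Omega_N^c}]\to-\infty\qquad\text{under (Wei)}.
\end{equation}

On $\Omega_N$, all Hessian norms and all critical values of $|\lambda|$ are at most $N^{C_1}$, for some $C_1\ge1$. Each coupling contributes a matrix of rank at most $p$ to the Hessian, so $\Delta(x)\le CN^{-\gamma_0}$ for all $x$. By Lemma~\ref{lem:det}, every critical point satisfies
\begin{equation}\label{eq:Dup}
 D\le a_N^Ne^{NU(r)+o(N)}.
\end{equation}

Put $k=N^{1-\delta}$, and let $C_2$ be a large constant. Given $x$, we build a set $S\subset[N]$ and write $x=(w,y)\in\R^S\times\R^{S^c}$. Start with the index of a largest coordinate of $x$, together with all indices of the couplings exceeding $\tau$ in absolute value. As long as $|y|^2>N^{-C_2}$ and $\norm y_\infty^2>|y|^2/k$, move a largest coordinate of $y$ into $S$. Each move multiplies $|y|^2$ by at most $1-1/k$. So the process stops with $|S|\le N^{1-\gamma_0/2}$, and only $e^{o(N)}$ sets can occur.

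Fix such a set, and put
\[
 n=N-|S|,\qquad\alpha=|y|^2,\qquad\beta=|w|^2=1-\alpha\ge1/N.
\]
Surface measure disintegrates as $\mathrm dx=\alpha^{-1/2}\dd w\dd y$, where $\mathrm dy$ is surface measure on $\{|y|^2=\alpha\}$.

The region $\alpha\le N^{-C_2}$ has area at most $CN^{-C_2N/4}$. To bound the density there, let $x_j$ be a largest coordinate, and choose one coupling for each monomial $z_iz_j^{p-1}$, $i\in[N]$. These couplings are mapped to $\nabla f(x)$ by a triangular matrix whose diagonal entries have modulus at least $N^{-(p-1)/2}$. So the density of $\nabla f(x)$ is at most $N^{pN}$. By \eqref{eq:Dup} and Lemma~\ref{lem:KR}, these regions contribute at most $N^{-N}$ to the mean count on $\Omega_N$, once $C_2$ is large.

In the remaining region $\alpha>N^{-C_2}$, and $y$ is \emph{flat}: $\norm y_\infty^2\le\alpha/k$. Call $I$ a \emph{bulk} index if at least two of its entries, counted with multiplicity, lie outside $S$. By construction, all bulk couplings are bounded by $\tau$. The other couplings contribute
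\[
 f_0(x)=F(w)+\ip{v(w)}y
\]
to $f$. Let $\sfp_x$ be the density of $\nabla(f-f_0)(x)$ when the bulk couplings are truncated, and define
\[
 \cK(w,\lambda)=a_N^Ne^{NU(r)}\int_{|y|^2=\alpha,\ y\text{ flat}}\sfp_x\bigl(\lambda x-\nabla f_0(x)\bigr)\dd y.
\]
This is a function of the non-bulk couplings. Lemma~\ref{lem:KR} gives, for any Borel set $B$,
\begin{equation}\label{eq:reduce}
 \E[\Crt_N(B)\1_{\Omega_N}]\le N^{-N}+e^{o(N)}\sup\E\,\cK(w,\lambda).
\end{equation}
The supremum runs over $S$ and $w$ as above, and over $\lambda=p\sqrt Nu$ with $u\in B$ and $|\lambda|\le N^{C_1}$.

\subsection{The density of the bulk gradient}

Let $L$ map the bulk couplings to $\nabla(f-f_0)(x)$, let $\Sigma=LL^{\mathsf T}$, and put $s=p(1-\beta^{p-1})$. Note that
\begin{equation}\label{eq:s}
 \frac1{p-1}\le\frac{p\alpha}s=\frac1{1+\beta+\dots+\beta^{p-2}}\le\frac1{1+\beta}.
\end{equation}

\begin{lemma}\label{lem:bulk}
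The $S^c\times S^c$ block of $\Sigma$ is $s\,\Id+p(p-1)yy^{\mathsf T}$. If $y$ is flat, $\norm{L^{\mathsf T}\xi}_\infty\le1/\tau$ and $\xi^{\mathsf T}\Sigma\xi\le N\log^3N$, then for all $z$,
\[
 \sfp_x(z)\le e^{o(N)}(2\pi s)^{-n/2}\exp\{-\ip\xi z+\tfrac12\xi^{\mathsf T}\Sigma\xi\}.
\]
\end{lemma}

\begin{proof}
Write $\xi=(aw+w',a'y+y')$ with $w'\perp w$ and $y'\perp y$. Let $T_j$ be the derivative of $w^{\otimes(p-j)}\otimes y^{\otimes j}$ in the direction $\xi$. It is a sum of at most $p+1$ orthogonal rank-one tensors, and
\[
 \xi^{\mathsf T}\Sigma\xi=\sum_{j=2}^p\binom pj|T_j|^2
 =\sum_{j=2}^p\binom pj\beta^{p-j}\alpha^j\Bigl[\bigl((p-j)a+ja'\bigr)^2+\frac{(p-j)|w'|^2}\beta+\frac{j|y'|^2}\alpha\Bigr].
\]
Taking $a=0$ and $w'=0$ gives the stated block. The formula also shows that $s$ is an eigenvalue of multiplicity at least $n-1$, and the terms $j=2$ and $j=p$ give $\Sigma\succeq N^{-C}\Id$. Hence $\det\Sigma\ge s^ne^{-o(N)}$.

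Since $j\ge2$, each rank-one summand of $T_j$ contains a factor $y$. By flatness, its entries are at most $k^{-1/2}$ times its norm. Each $(L^{\mathsf T}\xi)_I$ is a bounded multiple of an entry of some $T_j$, so $(L^{\mathsf T}\xi)_I^2\le Ck^{-1}\xi^{\mathsf T}\Sigma\xi$. Thus all leverages are at most $C/k$, and Lemma~\ref{lem:tilt}(a) applies.
\end{proof}

\subsection{An arbitrary localized field}

\begin{proposition}\label{prop:ball}
For all values of the non-bulk couplings,
\[
 \cK(w,\lambda)\le\exp\bigl(N\max\{\theta_p(u),0\}+o(N)\bigr),
\]
uniformly in the parameters of \eqref{eq:reduce}.
\end{proposition}

\begin{proof}
\emph{Step 1: the density.} Write $p_2=p(p-1)$ and $v=v(w)$. Take $\xi=(0,\zeta/\sqrt s)$ with $\norm\zeta_\infty\le\log N$. A $y$-derivative of a bulk monomial still contains a coordinate of $y$, so $\norm{L^{\mathsf T}\xi}_\infty\le Ck^{-1/2}\log N$. Also $\xi^{\mathsf T}\Sigma\xi\le pN\log^2N$. Lemma~\ref{lem:bulk} bounds the integrand of $\cK$ by $e^{o(N)}(2\pi s)^{-n/2}e^{-\Psi}$, where
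\[
 \Psi=\max_{\norm\zeta_\infty\le\log N}\Bigl\{\frac{\ip\zeta{\lambda y-v}}{\sqrt s}-\frac{|\zeta|^2}2-\frac{p_2\ip\zeta y^2}{2s}\Bigr\}.
\]
Let $h(a)=\max_{|b|\le\log N}(ab-b^2/2)$. Use $-p_2a^2/2=\min_t\{t^2/(2p_2)-ta\}$ with $a=\ip\zeta y/\sqrt s$. The minimax theorem gives $\Psi=\min_t\psi(t)$, where
\[
 \psi(t)=\frac{t^2}{2p_2}+\sum_{i\notin S}h\Bigl(\frac{(\lambda-t)y_i-v_i}{\sqrt s}\Bigr).
\]
Since $\psi''\le1/p_2+\alpha/s\le1$, we have $e^{-\Psi}\le\int e^{-\psi(t)}\dd t$.

\emph{Step 2: from the sphere to the ball.} Drop the flatness constraint and substitute $y=\sqrt s\,z$. Put $\hat\lambda=\lambda-t$ and $\hat v=v/\sqrt s$. By \eqref{eq:s}, $z$ ranges over a sphere whose radius lies in $[1/p,p^{-1/2}]$. Shrinking $z$ by a relative amount at most $N^{-2}(1+|\hat\lambda|)^{-1}$ changes $\sum_ih(\hat\lambda z_i-\hat v_i)$ by at most one. So the spherical integral is at most $CN^2(1+|\hat\lambda|)$ times
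\[
 \int_{|z|^2\le1/p}e^{-\sum_ih(\hat\lambda z_i-\hat v_i)}\dd z
 \le e^{\nu/(2p)}\prod_{i\notin S}\int_\R e^{-\nu z^2/2-h(\hat\lambda z-\hat v_i)}\dd z,
 \qquad\nu=(pN-\hat\lambda^2)_+.
\]
Now $e^{-h(a)}\le e^{-a^2/2}+e^{-(\log N)^2/4}e^{-|a|}$. Therefore each one-dimensional integral is at most $(1+o(1))\sqrt{2\pi/(\nu+\hat\lambda^2)}$, whatever $\hat v_i$ is. This gives
\[
 \cK\le e^{o(N)}a_N^Ne^{NU(r)}\int_\R(1+|\hat\lambda|)\,e^{-t^2/(2p_2)+\nu/(2p)}(\nu+\hat\lambda^2)^{-n/2}\dd t.
\]

\emph{Step 3: optimization.} The range $|t|>N^{C_1+1}$ contributes $o(1)$. Elsewhere we may replace $n$ by $N$ at a cost $e^{o(N)}$. With $\hat\lambda=a_Na$, the exponent divided by $N$ becomes
\[
 U(r)-\frac{(r-a)^2}2+\chi(a),\qquad
 \chi(a)=\begin{cases}\frac12+\frac12\log(p-1)-\frac{p-1}2a^2,&a^2\le\frac1{p-1},\\[1mm]-\log|a|,&a^2>\frac1{p-1}.\end{cases}
\]
Let $a$ be a maximizer. In the first case the value is at most $\theta_p(u)$, because $\min_a\{(r-a)^2+(p-1)a^2\}=u^2$. In the second case the first- and second-order conditions give $r=a+a^{-1}$ and $|a|\ge1$. The value is then zero, by \eqref{eq:U}.
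\end{proof}

\subsection{A sub-Gaussian localized field}

\begin{proposition}\label{prop:sg}
Assume {\rm(SG$_\sigma$)}. There is $c=c(p,\sigma)>0$ such that, uniformly for $|u|\le\log N$,
\[
 \frac1N\log\E\,\cK(w,\lambda)\le\min\Bigl\{\theta_p(u)+(1-\sigma^{-2})\frac{u^2}2,\ \max\{\theta_p(u),-c\}\Bigr\}+o(1).
\]
\end{proposition}

\begin{proof}
Take $\xi=tx/p$ with $|t|\le\sqrt N\log N$. Then $(L^{\mathsf T}\xi)_I=tm_I(x)=O(|t|/k)$. Moreover $\xi^{\mathsf T}\Sigma\xi=t^2(1-\varsigma)$, where $\varsigma=\beta^p+p\beta^{p-1}\alpha$ is the variance of $f_0(x)$. The $y$-sphere has area $(2\pi e\alpha/n)^{n/2}e^{o(N)}$. Let $\operatorname{Av}_y$ denote the average over it. Lemma~\ref{lem:bulk} and \eqref{eq:s} give
\begin{equation}\label{eq:linear}
 \cK\le\exp\Bigl\{N\Bigl[\theta_p(u)+\frac{u^2}2-\frac{\log(1+\beta)}2\Bigr]-t\sqrt Nu+\frac{t^2(1-\varsigma)}2+o(N)\Bigr\}\operatorname{Av}_ye^{tf_0(w,y)}.
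\end{equation}
Since $\E e^{tf_0}\le e^{\sigma^2t^2\varsigma/2}$, the choice $t=\sqrt Nu/\sigma^2$ proves the first bound.

The first bound is at most $-1$ when $|u|\ge u_1(p,\sigma)$, so it remains to treat $|u|\le u_1$. Choose $\eps>0$ with $\eps(u_1+pu_1^2)\le1/4$, and consider the event
\[
 |F(w)|\le\eps\sqrt N\beta^{p/2},\qquad|v(w)|^2\le(1+\eps)np\beta^{p-1}.
\]
The variable $F(w)$ has variance $\beta^p$, and the $v_i(w)$ are independent with variance $p\beta^{p-1}$. After normalization all of them satisfy (SG$_\sigma$). By the Chernoff and Bernstein inequalities, the event fails with probability at most $Ce^{-cN}$. By Proposition~\ref{prop:ball}, its complement contributes a rate of at most $\max\{\theta_p(u),0\}-c$.

On the event, take $t=\sqrt Nu$ in \eqref{eq:linear} and use $\operatorname{Av}_ye^{t\ip vy}\le e^{t^2|v|^2\alpha/(2n)}$. The resulting rate is at most
\[
 \theta_p(u)-\tfrac12\log(1+\beta)+\eps\beta(|u|+pu^2)\le\theta_p(u).\qedhere
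\]
\end{proof}

\section{Lower bounds by an inverse-determinant second moment}\label{sec:lower}

In this section all couplings are truncated. Fix $u\in\R$, and set
\begin{gather*}
 \lambda_0=p\sqrt Nu,\qquad\cW=[\lambda_0,\lambda_0+N^{-10}],\qquad\eta=N^{-2p-8},\qquad\varrho=N^{-6\delta},\\
 \cX=\{x\in\Sp:N^{-2}\le|x_i|\le N^{-1/2}\log N\text{ for all }i\}.
\end{gather*}
Then $|\cX|/|\Sp|\to1$. For Gaussian couplings, the density of $\nabla f(x)$ at $\lambda_0x$ is
\[
 \sfp_*=(2\pi)^{-N/2}p^{-(N+1)/2}e^{-Nu^2/2}.
\]
Put $Y=|\det(A+\ii\eta)|/D$. Call $(x,\lambda)\in\cX\times\cW$ \emph{good} if $Y\le\exp(N^{2\delta})$, and define
\[
 Z=\frac1{|\Sp|\,|\cW|\,\sfp_*}\sum_{(x,\lambda)\text{ good and critical}}\frac1{D(x,\lambda)}.
\]

\begin{proposition}\label{prop:Z}
We have $\E Z\to1$. If $\theta_p(u)>0$, then also $\E Z^2\to1$.
\end{proposition}

The proof takes four lemmas.

\subsection{Small singular values on the slice}

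We perturb the Hessian by rank-one matrices while keeping the gradient fixed. We then take a fractional moment, in the spirit of Aizenman and Molchanov \cite{AM}.

\begin{lemma}\label{lem:small}
Uniformly in $(x,\lambda)\in\cX\times\cW$,
\[
 \E[Y^{1/2};\,\nabla f(x)=\lambda x]\le2\exp(N^{3\delta/2})\,\sfp_*.
\]
\end{lemma}

\begin{proof}
For $i<N$ let $Q_i(z)=z_i^{p-2}(x_Nz_i-x_iz_N)^2$. Then
\[
 \nabla Q_i(x)=0,\qquad\nabla^2Q_i(x)=2x_i^{p-2}v_iv_i^{\mathsf T},\qquad v_i=x_Ne_i-x_ie_N\in x^\perp.
\]
Choose one coupling for each of the three monomials of $Q_i$, and call these couplings \emph{special}. The triples are disjoint because $p\ge3$. Rotate the $i$th triple so that one coordinate, $t_i$, points along the coefficient vector of $\pm Q_i$. That vector has norm at most $2$. With the right sign, increasing $t_i$ by one leaves $\nabla f(x)$ unchanged and adds $\gamma_iv_iv_i^{\mathsf T}$ to $A$, where $\gamma_i\ge N^{-2(p-2)}$. For $z\perp x$ we have $\sum_i\ip{v_i}z^2=x_N^2|z|^2+z_N^2$. Hence
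\[
 \mathsf G:=\sum_i\gamma_iv_iv_i^{\mathsf T}\succeq N^{-2p}\,\Id\quad\text{on }x^\perp.
\]

The function $P=\det A$ is affine in each $t_i$. Write $\partial_R=\prod_{i\in R}\partial_{t_i}$ for $R\subset[N-1]$. The quantity $|\det(A+\ii M)|$ is nondecreasing in $M\succ0$, because $\operatorname{Im}(A+\ii M)^{-1}\preceq0$. Therefore
\[
 |\det(A+\ii\eta)|\le|\det(A+\ii N^{-8}\mathsf G)|=\Bigl|\sum_R(\ii N^{-8})^{|R|}\partial_RP\Bigr|.
\]
With the convention $0/0=0$, it follows that
\begin{equation}\label{eq:Yhalf}
 Y^{1/2}\le\sum_RN^{-4|R|}\,|\partial_RP/P|^{1/2}.
\end{equation}

Next, condition on the special couplings. The leverages of $J\mapsto\nabla f(x)$ are at most $\ell=C(\log^2N/N)^{p-1}$. Deleting the special couplings therefore lowers $\Sigma$ and $\det\Sigma$ by a factor of at most $1-3N\ell=1-o(1)$. Apply Lemma~\ref{lem:tilt}(a) to the remaining couplings with $\xi=\lambda x/p^2$, so that $\norm\vartheta_\infty\le CN^{-1}\log^pN$. If the special couplings are $O(\tau)$, they shift $\ip\xi z$ by at most $CN\tau\norm\vartheta_\infty$. So the conditional density of $\nabla f(x)$ at $\lambda x$ is at most $\exp(N^{3\delta/2})\sfp_*$.

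Now fix $R$. Bound the joint density of each triple in $R$ by $CN$ times the indicator of the box $[-2\tau,2\tau]^3$ in the rotated coordinates. The slice does not depend on the $t_i$, so we may integrate them first. Since $\int_{-2\tau}^{2\tau}|a+bt|^{-1/2}\dd t\le C\sqrt\tau\,|b|^{-1/2}$, integrating one variable at a time gives
\[
 \int_{[-2\tau,2\tau]^R}|\partial_RP/P|^{1/2}\dd t_R\le(C\sqrt\tau)^{|R|}.
\]
The other two coordinates of each triple contribute $16\tau^2$. Thus
\[
 \E[|\partial_RP/P|^{1/2};\,\nabla f(x)=\lambda x]\le N^{2|R|}\exp(N^{3\delta/2})\,\sfp_*.
\]
Insert this in \eqref{eq:Yhalf}, and use $(1+N^{-2})^N\le2$.
\end{proof}

\subsection{The Gaussian two-point density}

The covariance computation below, and the fact that overlap zero dominates, are due to Subag \cite{Subag}. We include a short proof.

\begin{lemma}\label{lem:two}
Let $x,x'\in\Sp$ span a plane $\Pi$, and put $q=\ip x{x'}$. The covariance $\Sigma$ of $(\nabla f(x),\nabla f(x'))$, for couplings of variance one, preserves $\Pi\times\Pi$ and satisfies $\Sigma\succeq c(1-|q|)^3\Id$. The Gaussian density at $(\lambda_0x,\lambda_0x')$ has the form $\sfp_*^2\Upsilon(q)$. If $\theta_p(u)>0$, and $q$ is the overlap of two independent uniform points, then
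\[
 \E_q\bigl[\Upsilon(q)\1_{\{|q|\le1-1/N\}}\bigr]\to1.
\]
\end{lemma}

\begin{proof}
The components normal to $\Pi$ form $N-2$ independent pairs, each with variance $p$ and correlation $q^{p-1}$. They are independent of the components in $\Pi$.

On the circle $\Sp\cap\Pi$, the field $f$ is stationary with covariance $K(\psi)=\cos^p\psi$. The components in $\Pi$ are $pf$ and the angular derivative of $f$, at each of the two points. Pass to normalized sums and differences of the two values and of the two derivatives. This gives two independent blocks
\[
 \begin{pmatrix}1\pm K&\pm K'\\\pm K'&p\pm K''\end{pmatrix},\qquad\text{evaluated at }\psi=\arccos q.
\]
Let $\Gamma=\sum_{j=0}^{p-2}q^{2j}$. The determinants of the blocks are $p(1-q^2)(\Gamma\pm(p-1)q^{p-2})$. Since
\[
 \Gamma-(p-1)|q|^{p-2}=\frac12\sum_{j=0}^{p-2}\bigl(|q|^j-|q|^{p-2-j}\bigr)^2\ge(1-|q|)^2,
\]
the lower bound on $\Sigma$ follows.

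At $(\lambda_0x,\lambda_0x')$, the normalized sum of the two values is $\sqrt{2N}u$, and all other coordinates vanish. This gives
\[
 \Upsilon(q)=\frac{e^{Nu^2g(q)}}{(1-q^2)^{N/2}\,\Gamma^{(N-2)/2}\sqrt{\Gamma^2-(p-1)^2q^{2p-4}}},\qquad
 g(q)=\frac{(\Gamma-1)q^{p-2}}{(1+q^{p-2})(\Gamma+(p-1)q^{p-2})}.
\]
If $q^{p-2}\le0$, then $g\le0$. Otherwise apply the arithmetic--geometric mean inequality to both factors of the denominator, and then use the convexity of $\sinh$ on $[0,\frac12\log(p-1)]$. In either case,
\[
 g(q)\le\frac{\Gamma-1}{4\sqrt{(p-1)\Gamma}}=\frac{\sinh(\frac12\log\Gamma)}{2\sqrt{p-1}}\le\frac{p-2}{4(p-1)}\,\frac{\log\Gamma}{\log(p-1)}.
\]
We also have $\theta_p(u)\le\frac12\log(p-1)-\frac{p-2}{4(p-1)}u^2$. Consequently, when $\theta_p(u)>0$,
\[
 u^2g(q)-\tfrac12\log\Gamma\le-\frac{\theta_p(u)}{\log(p-1)}\log\Gamma\le-cq^2.
\]

The overlap has density $(1+o(1))\sqrt{N/2\pi}\,(1-q^2)^{(N-3)/2}$. Multiplied by $\Upsilon$, this is $\sqrt{N/2\pi}\exp\{N(u^2g-\frac12\log\Gamma)\}$ times a prefactor. The prefactor tends to one as $q\to0$ and $N\to\infty$, is bounded for $|q|\le1/2$, and is at most $N^C$ for $|q|\le1-1/N$. So the range $|q|>1/2$ contributes $o(1)$. On the rest, substitute $q=t/\sqrt N$. Since $g(q)=O(|q|^3)$, dominated convergence gives the limit $1$.
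\end{proof}

\subsection{Averaging over signs}

For $p=3$, the correction in Lemma~\ref{lem:tilt}(b) need not be small at every point. It disappears on averaging over coordinate reflections. Let $\sfp_x$ and $\sfp_{x,x'}$ now denote the densities of $\nabla f(x)$ and $(\nabla f(x),\nabla f(x'))$. Let $\eps$ be uniform on $\{\pm1\}^N$, acting coordinatewise.

\begin{lemma}\label{lem:signs}
Uniformly over $x,x'\in\cX$ with $|x\pm x'|\ge\varrho$, and over $\lambda,\lambda'\in\cW$,
\[
 \E_\eps\,\sfp_{\eps x}(\lambda\eps x)=(1+o(1))\sfp_*,\qquad
 \E_\eps\,\sfp_{\eps x,\eps x'}(\lambda\eps x,\lambda'\eps x')=(1+o(1))\sfp_*^2\Upsilon(q).
\]
\end{lemma}

\begin{proof}
We prove the second statement. The first is proved in the same way, using $\Sigma\succeq\Id$.

Let $z=(\lambda x,\lambda'x')$ and $\xi=\Sigma^{-1}z$. Lemma~\ref{lem:two} gives $\Sigma\succeq cN^{-36\delta}\Id$. Hence $\sfp^G(z)=(1+o(1))\sfp_*^2\Upsilon(q)$, and
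\[
 \ell_I\le CN^{36\delta}(\log^2N/N)^{p-1},\qquad|\xi|\le CN^{1/2+36\delta}.
\]
Both halves of $\xi$ lie in $\Pi$. This plane has the orthonormal basis $(x\pm x')/|x\pm x'|$, whose entries are at most $2N^{-1/2+6\delta}\log N$. Therefore $\norm\xi_\infty\le CN^{42\delta}\log N$, and $\norm\vartheta_\infty\le N^{(1-p)/2+1/20}$. So Lemma~\ref{lem:tilt}(b) applies.

Replacing $(x,x')$ by $(\eps x,\eps x')$ preserves $q$ and every $\ell_I$, and multiplies $\vartheta_I$ by $\eps_I=\eps_{i_1}\cdots\eps_{i_p}$. The correction thus has the form $\exp\sum_Ic_I\eps_I$, with $|c_I|\le CN^{3(1-p)/2+3/20}$. Flipping one sign changes this sum by at most $CN^{p-1}\max_I|c_I|\le CN^{-17/20}$. Its mean obeys the same bound, since only $O(N^{p/2})$ of the $\eps_I$ have nonzero mean. Jensen's inequality and the bounded-differences inequality give $\E_\eps\exp\sum_Ic_I\eps_I=1+o(1)$.
\end{proof}

\subsection{Nearby critical points}

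Let $\cE$ be the event \eqref{eq:good}.

\begin{lemma}\label{lem:near}
On $\cE$, every ball of radius $\varrho$ contains at most $\exp(CN^{1-\delta})$ good critical points.
\end{lemma}

\begin{proof}
By polarization, the derivatives of $f$ up to order three are bounded on the unit ball by $b=CN^{1/2+2\delta}$. Let $(x,\lambda)$ and $(x',\lambda')$ be distinct good critical points in the given ball, and put $h=x'-x$. Since $\ip xh=-|h|^2/2$, we have $\lambda'-\lambda=p(f(x')-f(x))=O(b|h|^2)$. Expanding $\nabla f(x')$ around $x$ gives
\begin{equation}\label{eq:null}
 |(\nabla^2f(x)-\lambda)h|\le Cb|h|^2.
\end{equation}
At a good point the least singular value of $A$ is at least $\eta/Y\ge\eta\exp(-N^{2\delta})$. Project \eqref{eq:null} to $x^\perp$, and use $\ip xh=-|h|^2/2$ again. This yields $|h|\ge\exp(-2N^{2\delta})$.

Now fix any $x_0\in\Sp$ in the ball. By \eqref{eq:null},
\[
 |(\nabla^2f(x_0)-\lambda_0)h|\le Cb\varrho|h|\le CN^{1/2-4\delta}|h|.
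\]
Let $V$ be the span of the eigenvectors of $\nabla^2f(x_0)-\lambda_0$ whose eigenvalues have modulus at most $N^{1/2-3\delta}$. The last display shows that the projection of $h$ to $V$ has norm at least $|h|/2$. By \eqref{eq:good}, $\dim V\le CN^{1-3\delta}$. So the good critical points project to a $\frac12\exp(-2N^{2\delta})$-separated subset of the unit ball of $V$. A volume comparison proves the lemma.
\end{proof}

\subsection{The two moments}

We record two bounds on $Z$. First, Lemma~\ref{lem:det}, Stirling's formula and \eqref{eq:theta} show that
\begin{equation}\label{eq:term}
 \text{on $\cE$, each term of $Z$, including its normalization, is at most }e^{-N\theta_p(u)+o(N)}.
\end{equation}
Second, a good point has $D\ge\eta^N\exp(-N^{2\delta})$, so $Z\le N^{CN}$ almost surely. Lemma~\ref{lem:esd} then gives
\begin{equation}\label{eq:offE}
 \E[(Z+Z^2)\1_{\cE^c}]\to0.
\end{equation}

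\begin{proof}[Proof of Proposition~\ref{prop:Z}]
The weight $1/D$ cancels the Jacobian in Lemma~\ref{lem:KR}, so
\[
 \E Z=\frac1{|\Sp||\cW|\sfp_*}\int_\cX\int_\cW\E[\1_{\rm good};\,\nabla f(x)=\lambda x]\dd\lambda\dd x.
\]
By Lemma~\ref{lem:small} and Markov's inequality, removing the indicator changes the integrand by $o(\sfp_*)$. The set $\cX$ is invariant under coordinate reflections, so Lemma~\ref{lem:signs} gives $\E Z\to1$.

Let $\theta_p(u)>0$, and expand $Z^2$ as a sum over pairs. For the pairs with $|x\pm x'|\ge\varrho$, apply Lemma~\ref{lem:KR} and drop both indicators. This set of pairs is invariant under simultaneous reflections. By Lemmas~\ref{lem:signs} and~\ref{lem:two}, its contribution has mean at most $1+o(1)$.

On $\cE$, Lemma~\ref{lem:near} and \eqref{eq:term} bound the contribution of the remaining pairs by $e^{-N\theta_p(u)+o(N)}Z$, whose mean tends to zero. Together with \eqref{eq:offE}, this gives $\E Z^2\le1+o(1)$. The reverse inequality follows from $\E Z\to1$.
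\end{proof}

\section{The localized obstruction and proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:quenched} and~\ref{thm:annealed}]
\emph{Lower bounds.} Truncating all couplings amounts to conditioning on an event of probability $1-o(1)$, so we may assume they are truncated. Let $u$ be an interior point of $B$. By \eqref{eq:term},
\[
 \Crt_N(B)\ge e^{N\theta_p(u)-o(N)}Z\1_\cE.
\]
Proposition~\ref{prop:Z} and \eqref{eq:offE} give $\E[Z\1_\cE]\to1$. If $\theta_p(u)>0$, they also give $Z\1_\cE\to1$ in probability. Optimizing over $u$ proves Theorem~\ref{thm:annealed}(i) and the lower bound in Theorem~\ref{thm:quenched}.

\emph{Upper bounds.} By \eqref{eq:reduce} and Proposition~\ref{prop:ball},
\[
 \E[\Crt_N(B)\1_{\Omega_N}]\le\exp\bigl(N\max\{\theta_p(B),0\}+o(N)\bigr).
\]
Markov's inequality and $\Pp(\Omega_N)\to1$ complete the proof of Theorem~\ref{thm:quenched}. Adding \eqref{eq:offOmega} proves Theorem~\ref{thm:annealed}(ii).

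Under (SG$_\sigma$), a net of size $e^{CN\log N}$ shows that
\[
 \Pp\bigl(\Omega_N\cap\{\sup\nolimits_\Sp|f|>\sqrt N\log N\}\bigr)\le e^{-cN\log^2N}.
\]
By the ceiling in Lemma~\ref{lem:KR}, we may therefore replace $B$ by $B\cap[-\log N,\log N]$. Now \eqref{eq:offOmega}, \eqref{eq:reduce} and Proposition~\ref{prop:sg} prove Theorem~\ref{thm:annealed}(iii).
\end{proof}

The converse uses the coherent block on about $N^{1/p}$ coordinates from \cite{Kim}. We price it optimally with Cram\'er's theorem.

\begin{lemma}\label{lem:block}
If the couplings are i.i.d.\ with law $\mu$, then $\underline\Theta(B_u)\ge-u^2/(2\sigma_\mu^2)$ for every $u>0$.
\end{lemma}

\begin{proof}
Fix $b\ne0$ and $u'>u$, and let $x=j^{-1/2}(e_1+\dots+e_j)$. Let $\bar J$ be the average of the couplings whose indices are distinct and lie in $[j]$, and let $M$ be their number. Choose $j=j(N)$ so that $M/N\to u'^2/b^2$. In both models,
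\[
 f(x)=(1+o(1))\sqrt M\,\bar J+f_1,
\]
where $f_1$ is centered, is independent of $\bar J$, and has variance $o(1)$. If $\bar J$ is close enough to $b$ and $|f_1|\le1$, then $|f(x)|\ge\sqrt Nu$. The maximum or the minimum of $f$ is then counted by $\Crt_N(B_u)$.

The lower bound in Cram\'er's theorem needs no exponential moments \cite[Theorem~2.2.3]{DZ}. It gives $\underline\Theta(B_u)\ge-u'^2\Lambda^*(b)/b^2$, where $\Lambda^*$ is the Legendre transform of $\Lambda$. Put $\iota=\inf_{b\ne0}\Lambda^*(b)/b^2$. If $\iota>0$, then duality gives $\Lambda(t)\le t^2/(4\iota)$. So in all cases $\iota\le1/(2\sigma_\mu^2)$. Optimize over $b$ and let $u'\downarrow u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The first assertion follows from parts (i) and (ii) of Theorem~\ref{thm:annealed}, and case (i) follows from parts (i) and (iii).

In case (ii), define $E_\mu>E_0$ by $\theta_p(E_\mu)=-c(p,\sigma_\mu)$. The first bound in Theorem~\ref{thm:annealed}(iii) gives the universal range. The second bound, Lemma~\ref{lem:block}, and $\theta_p(u)=-u^2/2+O(\log u)$ give the asymptotics.

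In case (iii), Lemma~\ref{lem:block} gives $\underline\Theta(B_u)\ge0$. Combine this with parts (i) and (ii) of Theorem~\ref{thm:annealed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
We use the proposition of \cite{Kim} on bounded moment matching with a remote bump. For each $j\ge1$ and all large $b$, it provides a symmetric, compactly supported law $\mu_b$ with a smooth density, the Gaussian moments through order $2j$, and
\[
 \mu_b([b,b+1])=e^{-l},\qquad l=\log(2b^{2j+2}).
\]
Then $\Lambda(2l/b)\ge l$, so $\sigma_{\mu_b}^2\ge b^2/(2l)\to\infty$. Since $\theta_p(u)<0$, Lemma~\ref{lem:block} proves the claim for large $b$.
\end{proof}

\section{Outlook}

For couplings with a bounded density, the law of the disorder influences the complexity only at energies beyond $E_0$, where the Gaussian model typically has no critical points. Two questions remain.

\begin{openproblem}[Laws with atoms]
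Does Theorem~\ref{thm:quenched} hold for Rademacher couplings without added noise?
\end{openproblem}

The annealed statement cannot hold literally in that case, since the critical set is infinite with positive probability \cite{CLS}. One would have to count isolated critical points instead. Our use of a density in Lemmas~\ref{lem:KR}, \ref{lem:llt} and~\ref{lem:small} would have to be replaced by arithmetic anti-concentration.

\begin{openproblem}[The intermediate class]
When $1<\sigma_\mu<\infty$, does $N^{-1}\log\E\Crt_N(B_u)$ converge for every $u$, and what is its limit?
\end{openproblem}

The matrix case \cite{CDG} suggests a variational formula over localized profiles at several scales.

\end{document}
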